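\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[text={6.5in,9in},centering,letterpaper]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\CP}{\mathbb{C}P^2}
\newcommand{\CPb}{\overline{\mathbb{C}P^2}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Ll}{\mathcal{L}}

\subjclass[2020]{57K43, 57R55, 14J29}
\title[Surgery along cusps and exotic $4$-manifolds]{Surgery Along Cusps of Ball Quotients and Exotic $4$-Manifolds with $c_1^2=9\chi_h-9$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct simply connected minimal symplectic $4$-manifolds with $c_1^2=9\chi_h-9$ and arbitrarily large signature. They are obtained from compactified ball quotients by replacing neighborhoods of the elliptic curves at the cusps with the complement of a plane cubic. Infinitely many of the resulting homeomorphism types carry infinitely many smooth structures which are minimal and symplectic. We also show that for each $n\geq 1$ the line $c_1^2=9\chi_h-n$ contains the invariants of minimal complex surfaces of general type with arbitrarily large $\chi_h$.
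\end{abstract}

\maketitle

\section{Introduction}

Karakurt and Starkston \cite{KS} generalized the rational blow-down of Fintushel and Stern \cite{FS} to \emph{star surgery}, in which a negative definite star shaped plumbing is exchanged for another convex filling of its boundary. They obtained symplectic exotic copies of $\CP\#k\CPb$ for $k=6,7,8$, and their aim was to make $k$ small.

This aim makes sense for every value of $b_2^+$. For a closed symplectic $4$-manifold with Euler characteristic $e$ and signature $\sigma$, write $\chi_h=(e+\sigma)/4$ and $c_1^2=2e+3\sigma$, and call
\[
\delta=9\chi_h-c_1^2=(e-3\sigma)/4
\]
the \emph{defect}. If the manifold is simply connected and not spin, it is homeomorphic to
\[
(2\chi_h-1)\CP\,\#\,(\chi_h-1+\delta)\CPb ,
\]
so $\delta$ is the number $k$ above when $\chi_h=1$. Complex surfaces of general type satisfy the Bogomolov--Miyaoka--Yau (BMY) inequality $\delta\geq 0$, and it is conjectured that simply connected symplectic $4$-manifolds do too.

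In this paper we show that a plumbing surgery produces simply connected manifolds of defect nine, the defect of the rational elliptic surface, with signature as large as we like. Call an integer $f\geq 2$ \emph{admissible} if $-1$ is a square modulo $f$. For instance $r^2+1$ is admissible for every $r\geq1$.

\begin{theorem}\label{theo:main}
For every admissible $f$ there are simply connected minimal symplectic $4$-manifolds $X_f$ and $X_f'$ satisfying
\[
c_1^2=9\chi_h-9,
\]
with $\chi_h(X_f)=3f^2$ and $\chi_h(X_f')=3f^2+1$. They are homeomorphic but not diffeomorphic to
\[
(6f^2-1)\CP\#(3f^2+8)\CPb\qquad\text{and}\qquad(6f^2+1)\CP\#(3f^2+9)\CPb
\]
respectively.
\end{theorem}

The plumbing we use has a single vertex, a torus of square $-9$. We find such tori at the cusps of certain finite covers of Hirzebruch's noncompact ball quotient \cite{Hir}. The defect of a compactified ball quotient is determined by the self-intersections of its cusp curves. The first step of the construction is to choose covers whose degree tends to infinity while the number of cusps and their self-intersections stay fixed. This step has a consequence for complex surfaces.

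\begin{theorem}\label{theo:complex}
For every $n\geq 1$ and every admissible $f$ there is a minimal complex projective surface of general type with $\chi_h=n(f^2-1)/3$ and $c_1^2=9\chi_h-n$. In particular the smallest positive defect, $\delta=1$, occurs for infinitely many values of $\chi_h$.
\end{theorem}

These surfaces have infinite fundamental groups. The second step is to kill the fundamental group with a number of surgeries that does not depend on $f$. We locate two loops in Hirzebruch's ball quotient which lift to all of our covers, and we prove that when $n=9$, killing these two loops alone reduces the fundamental group of the cover to $\Z^2$. One further surgery kills the rest.

The manifold $X'_f$ contains a symplectic torus with simply connected complement, so knot surgery gives the following.

\begin{theorem}\label{theo:infinite}
For every admissible $f$, infinitely many mutually non-diffeomorphic minimal symplectic $4$-manifolds are homeomorphic to $(6f^2+1)\CP\#(3f^2+9)\CPb$. So are infinitely many mutually non-diffeomorphic smooth $4$-manifolds which have no symplectic structure.
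\end{theorem}

The geography of simply connected symplectic $4$-manifolds is now well understood in negative and zero signature; see \cite{AP,Bay} and the references there. In positive signature, families with $c_1^2/\chi_h\to 9$ were constructed by Stipsicz \cite{Sti} and Niepel \cite{Nie}. Roulleau and Urz\'ua \cite{RU} found such families of simply connected complex surfaces, and Fushida-Hardy, Harris and Park \cite{FHP} used them to build exotic spin manifolds. In each of these families the defect tends to infinity. In \cite{FHP}, for example, it grows like $\chi_h^{3/5}$.

Branched covers of Hirzebruch's configuration go back to \cite{Hir}, and were developed further by Stover and Urz\'ua \cite{SU} and by Di Cerbo and Golla \cite{DG}. Unbranched covers with four cusps appear in work of Stover \cite{Sto}. For $n=1$ and $f=2$, the construction in Theorem \ref{theo:complex} is that of Polizzi, Rito and Roulleau \cite{PRR}. The surgery is a special case of Gompf's symplectic sum \cite{Gom}. Our contributions are the choice of branching data in Lemma \ref{l:character} and the fundamental group calculation in Propositions \ref{p:abelian} and \ref{p:collapse}. We do not settle the symplectic BMY conjecture. Our values of $\chi_h$ form a sparse set, and we do not decide whether a defect less than nine occurs for simply connected manifolds of unbounded signature.

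The paper is arranged as follows. Section \ref{s:surgery} describes the surgery. In Section \ref{s:arrangement} we study the fundamental group and first homology of an infinite cover of Hirzebruch's ball quotient. The branched covers are constructed in Section \ref{s:covers}, where Theorem \ref{theo:complex} is proved. We prove Theorem \ref{theo:main} in Section \ref{s:exotic} and Theorem \ref{theo:infinite} in Section \ref{s:infinite}.

\section{Cubic surgery}\label{s:surgery}

\subsection{Description}
We use the symplectic sum in the following form.

\begin{theorem}[Theorem 1.4 of \cite{Gom}]\label{theo:gompf}
Let $F_1\subset Z_1$ and $F_2\subset Z_2$ be closed connected symplectic surfaces in closed symplectic $4$-manifolds, with opposite self-intersections, identified by an area preserving diffeomorphism. For every fiber orientation reversing isomorphism of their normal bundles, the manifold $(Z_1\setminus\nu F_1)\cup(Z_2\setminus\nu F_2)$ has a symplectic form which agrees with the given forms outside small neighborhoods of the $F_i$.
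\end{theorem}

Let $W$ be the complement of an open tubular neighborhood of a smooth cubic curve in $\CP$. The cubic is a torus of square $9$, and rescaling the Fubini--Study form gives it any desired area. So if $T\subset Z$ is a symplectic torus of square $-9$, the manifold
\[
Z'=(Z\setminus\nu T)\cup W
\]
is symplectic. We say that $Z'$ is obtained by \emph{cubic surgery} along $T$.

\begin{remark}
This is a genus one relative of star surgery. The disk bundle of Euler number $-2m$ over a torus has an involution with four isolated fixed points. The quotient resolves to the star shaped plumbing with central weight $-m-2$ and four arms of weight $-2$. For $m=3$ and $m=4$ these are the plumbings $\mathcal S_2$ and $\mathcal K$ of \cite{KS}.
\end{remark}

\subsection{Properties of the filling $W$}

\begin{lemma}\label{l:numbers}
Cubic surgery increases $e$ by $3$ and $\sigma$ by $1$. Thus it increases $\chi_h$ by $1$ and preserves $\delta$.
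\end{lemma}

\begin{proof}
The neighborhood $\nu T$ has $(e,\sigma)=(0,-1)$. By additivity in $\CP$, the filling $W$ has $(e,\sigma)=(3,0)$.
\end{proof}

\begin{lemma}\label{l:gluing}
The group $\pi_1(W)\cong\Z/3$ is generated by the circle fiber of $\partial W=\partial\nu T$. If $\gamma$ is a loop in $\partial\nu T$ which projects to a primitive class in $H_1(T;\Z)$, then the gluing can be chosen so that $\gamma$ is null-homotopic in $W$.
\end{lemma}

\begin{proof}
The first statement is Zariski's calculation for smooth plane curves \cite{Zar}. For the second, start with any gluing and rotate the circle fibers by a map $g\colon T\to S^1$. This changes the class of $\gamma$ in $\pi_1(W)$ by $d$ times the fiber, where $d$ is the degree of $g$ along the projection of $\gamma$. The projection is primitive, so every integer $d$ occurs.
\end{proof}

\section{Algebraic topology of Hirzebruch's configuration}\label{s:arrangement}

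\subsection{Conventions}
Let $\zeta=e^{\pi i/3}$, so that $\zeta^2=\zeta-1$. Put $\Oo=\Z[\zeta]$ and $\Lambda=\Oo^2\subset\C^2$. In the coordinates $(z,w)$ of $\C^2$, define
\[
\ell_1=w,\qquad \ell_2=z,\qquad \ell_3=w-z,\qquad \ell_4=w-\zeta z,\qquad\qquad \Ll_i=\ell_i^{-1}(\Oo).
\]
Each $\Ll_i$ is a union of parallel complex lines. The determinant of any two of the $\ell_i$ is a unit of $\Oo$, so $\Ll_i\cap\Ll_j=\Lambda$ for $i\neq j$. Hence the $\Ll_i/\Lambda$ are four elliptic curves in $\C^2/\Lambda$ which meet only at the origin. This is the configuration of \cite{Hir}.

We introduce real coordinates $(u,v,s,t)$ by
\[
z=(u+t)+s\zeta,\qquad w=t\zeta+(v+s)\zeta^2 .
\]
Then $\Lambda=\Z^4$, with standard basis $e_u,e_v,e_s,e_t$. Note that $s$ depends only on $z$, and $t$ depends only on $w$. We have
\[
\ell_3=-(u+s)+(v+t)\zeta^2,\qquad \ell_4=-u\zeta+v\zeta^2 .
\]
The lattices $\Lambda_i=\Lambda\cap\ker\ell_i$ are therefore
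\begin{equation}\label{e:lattices}
\Lambda_1=\langle e_u,\,e_s-e_v\rangle,\quad
\Lambda_2=\langle e_v,\,e_t-e_u\rangle,\quad
\Lambda_3=\langle e_s-e_u,\,e_t-e_v\rangle,\quad
\Lambda_4=\langle e_s,\,e_t\rangle .
\end{equation}
The curve $\Ll_i/\Lambda$ is Poincar\'e dual to the pullback $\omega_i$ under $\ell_i$ of the unit area form of $\C/\Oo$. Since $(1,\zeta)$, $(1,\zeta^2)$ and $(\zeta,\zeta^2)$ are positively oriented bases of $\Oo$,
\[
\omega_1=dt\wedge(dv+ds),\quad \omega_2=(du+dt)\wedge ds,\quad
\omega_3=-(du+ds)\wedge(dv+dt),\quad \omega_4=-du\wedge dv .
\]
In particular
\begin{equation}\label{e:forms}
\omega_1-\omega_2=-du\wedge ds-dv\wedge dt,\qquad
\omega_3-\omega_4=-du\wedge dt+dv\wedge ds-ds\wedge dt .
\end{equation}

Let $\Pi=\langle e_u,e_v\rangle$, so that $\C^2/\Pi=(\C/\Z)\times(\C/\zeta^2\Z)$. Blow up $\C^2/\Pi$ at all points of $\Lambda/\Pi$, and remove the proper transforms of the four sets $\Ll_i/\Pi$. Call the resulting open manifold $V$, and put $\Gamma=\pi_1(V)$.

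We study $V$ using the map $p=(s,t)\colon V\to\R^2$. Divide $\R^2$ into the open unit squares, open edges and vertices of the integer grid. For $(s,t)\notin\Z^2$, the fiber $p^{-1}(s,t)$ is the torus $\R^2/\Z^2$, with coordinates $(u,v)$, from which we have removed
\begin{itemize}
\item the circle $\{v=-s\}\subset\Ll_1/\Pi$, if $t\in\Z$;
\item the circle $\{u=-t\}\subset\Ll_2/\Pi$, if $s\in\Z$;
\item the point $(-s,-t)\in\Ll_3/\Pi$ and the point $(0,0)\in\Ll_4/\Pi$.
\end{itemize}
The two points are distinct, and over an edge neither of them lies on the removed circle.

In a fiber over the square $Q_0=(0,1)^2$, consider the circles
\[
x=\{v=b\},\qquad x'=\{v=b'\},\qquad y=\{u=a\},
\]
where $-1<b<-t<b'<0$ and $-1<a<-s$. Orient them by the coordinates $u$ and $v$. The parameters range over connected sets, so the free homotopy classes of $x$, $x'$ and $y$ in $p^{-1}(Q_0)$ are well defined. We will use three particular representatives.
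\begin{itemize}
\item With $t$ near $0$ and $b=-s$, the loop $x$ is a push-off of a circle in $\Ll_1/\Pi$ over the bottom edge of $Q_0$.
\item With $t$ near $1$ and $b'=-s$, the loop $x'$ is a push-off of a circle in $\Ll_1/\Pi$ over the top edge.
\item With $s$ near $0$ and $a=-t$, the loop $y$ is a push-off of a circle in $\Ll_2/\Pi$ over the left edge.
\end{itemize}

\subsection{The fundamental group of $V$}
Let $Q$ be a square and $\varepsilon$ one of its edges. Let $Q_\varepsilon$ be the open rectangle consisting of $Q$, $\varepsilon$ and the square on the other side of $\varepsilon$. Take a base point in $p^{-1}(Q)$, and let
\[
F(Q)\subset\Gamma(Q,\varepsilon)\subset\Gamma
\]
be the images of $\pi_1(p^{-1}(Q))$ and $\pi_1(p^{-1}(Q_\varepsilon))$. The circles removed over $\varepsilon$ sweep out an annulus. By a \emph{meridian of $\varepsilon$} we mean a small normal circle of this annulus, joined to the base point by a path in $p^{-1}(Q)$.

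\begin{lemma}\label{l:edge}
The group $\Gamma(Q,\varepsilon)$ is generated by $F(Q)$ and any one meridian of $\varepsilon$.
\end{lemma}

\begin{proof}
The two removed points are disjoint sections of the torus bundle over $Q_\varepsilon$, and they miss the removed circles. By isotopy extension,
\[
p^{-1}(Q_\varepsilon)\cong\bigl((\Sigma\times(-1,1))\setminus(\gamma\times\{0\})\bigr)\times(0,1),
\]
where $\Sigma$ is a twice punctured torus, $\gamma\subset\Sigma$ is a simple closed curve, and $p^{-1}(Q)$ corresponds to $\Sigma\times(-1,0)\times(0,1)$. Cut the three dimensional factor along the annulus $\gamma\times(0,1)$. The inclusion of $\Sigma\times(-1,0)$ into what remains is a homotopy equivalence, and a meridian crosses the annulus exactly once. The claim follows from van Kampen's theorem.
\end{proof}

\begin{lemma}\label{l:vertex}
The subgroup $\Gamma(Q,\varepsilon)$ is the same for all four edges $\varepsilon$ of $Q$.
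\end{lemma}

\begin{proof}
It suffices to compare a horizontal edge $\varepsilon$ with a vertical edge $\varepsilon'$. After translating by an element of $\Lambda$, we may assume that their common vertex is the origin. For small $\rho>0$, let $P$ be the part of $V$ lying over the polydisk $\{|z|<\rho,\ |w|<\rho\}$. The map
\[
w/z\colon P\longrightarrow\mathbb{C}P^1\setminus\{0,1,\zeta,\infty\}
\]
is a disk bundle, and hence a homotopy equivalence. Moving the base point within $p^{-1}(Q)$ does not affect the statement, so we take it to be a point $(z_0,w_0)\in P\cap p^{-1}(Q)$.

The slice $P\cap\{z=z_0\}$ lies in $p^{-1}(Q_\varepsilon)$, because $s$ is constant on it and $t$ is small. The map $w/z$ identifies this slice with a disk of radius $\rho/|z_0|>1$ punctured at $0$, $1$ and $\zeta$. So the slice carries all of $\pi_1(P)$, and the image of $\pi_1(P)$ lies in $\Gamma(Q,\varepsilon)$. The slice $P\cap\{w=w_0\}$ shows in the same way that this image lies in $\Gamma(Q,\varepsilon')$.

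The set $P\cap p^{-1}(Q)$ is connected, since it is a convex open subset of $\C^2$ with two complex lines removed. Therefore $P$ contains a meridian of $\varepsilon$ and a meridian of $\varepsilon'$, together with their connecting paths. Each of the two subgroups contains both of these meridians and $F(Q)$. They are equal by Lemma \ref{l:edge}.
\end{proof}

\begin{lemma}\label{l:generate}
If $\varepsilon$ is the top edge of $Q_0$, then $\Gamma(Q_0,\varepsilon)=\Gamma$.
\end{lemma}

\begin{proof}
The strip $S=(0,1)\times\R$ is the union of the rectangles $(0,1)\times(j-1,j+1)$, $j\in\Z$. Consecutive rectangles meet in a square, whose preimage is connected. By Lemma \ref{l:vertex}, the fundamental groups of the preimages of consecutive rectangles have the same image in $\Gamma$. It follows from van Kampen's theorem that the image of $\pi_1(p^{-1}(S))$ is $\Gamma(Q_0,\varepsilon)$.

It remains to see that $\pi_1(p^{-1}(S))\to\Gamma$ is onto. This is the standard argument for fibrations without multiple fibers; compare \cite[Lemma 1.5]{Nor}. Let $V^*$ be the complement in $V$ of the exceptional curves. Then $\pi_1(V^*)\to\Gamma$ is onto, and
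\[
z\colon V^*\longrightarrow(\C\setminus\Oo)/\Z
\]
is a fiber bundle with connected fiber. The image $\Phi\subset\Gamma$ of the fundamental group of the fiber is normal, and $\Gamma/\Phi$ is a quotient of the fundamental group of the base. A small loop around the puncture $z=0$ lifts to the boundary of a small disk in the line $w=2z$, and the proper transform of this disk lies in $V$. Translates of the disk do the same for the other punctures. Hence $\Gamma/\Phi$ is a quotient of $\pi_1(\C/\Z)$. Now $p^{-1}(S)$ is the full preimage under $z$ of the annulus $\{0<s<1\}$, which carries $\pi_1(\C/\Z)$. So the image of $\pi_1(p^{-1}(S))$ contains $\Phi$ and maps onto $\Gamma/\Phi$.
\end{proof}

\begin{proposition}\label{p:abelian}
The quotient of $\Gamma$ by the normal closure of $x$ and $y$ is abelian. It is generated by a meridian of $\Ll_1$ and a meridian of $\Ll_3$.
\end{proposition}

\begin{proof}
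A fiber over $Q_0$ is a twice punctured torus, in which $x$ and $y$ are simple closed curves meeting once. Killing $x$ and $y$ reduces its fundamental group to that of a twice punctured sphere. So the image of $F(Q_0)$ in the quotient is cyclic, generated by a loop $m$ around the puncture $(-s,-t)$. This loop is a meridian of $\Ll_3$. The curves $x$ and $x'$ bound an annulus which contains this puncture and not the other one. Hence $x'=m^{\pm1}$ in the quotient.

By Lemmas \ref{l:edge} and \ref{l:generate}, $\Gamma$ is generated by $F(Q_0)$ and a meridian $\tau$ of the top edge, which is a meridian of $\Ll_1$. Since $x'$ is a push-off of a circle removed over that edge, $x'$ and $\tau$ lie on a common torus in $V$. If we join them to the base point by the same path in $p^{-1}(Q_0)$, they commute. The quotient is thus generated by the commuting elements $m$ and $\tau$.
\end{proof}

\subsection{The first homology of $V$}
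The lattice $\Lambda$ acts on $V$ by translations. We orient meridians by the complex orientation of the normal direction.

\begin{lemma}\label{l:homology}
All meridians of $\Ll_i$ represent the same class $\mu_i\in H_1(V;\Z)$, and $\mu_2=-\mu_1$, $\mu_4=-\mu_3$. For $\lambda=je_s+ke_t\in\Lambda$,
\[
[x+\lambda]-[x]=\pm(j\mu_1+k\mu_3),\qquad [y+\lambda]-[y]=\pm(k\mu_1-j\mu_3).
\]
\end{lemma}

\begin{proof}
The sets $\Ll_3/\Pi$ and $\Ll_4/\Pi$ are graphs over the $(s,t)$-plane. They are connected, so $\mu_3$ and $\mu_4$ are well defined. Since $\omega_3(e_u,e_v)=\omega_4(e_u,e_v)=-1$, a fiber over $Q_0$ gives the relation $\mu_3+\mu_4=0$. The components of $\Ll_1/\Pi$ are indexed by $t\in\Z$, and those of $\Ll_2/\Pi$ by $s\in\Z$. Write $\mu_1^{t}$ and $\mu_2^{s}$ for their meridians. The four times punctured exceptional curve over the vertex $(s,t)$ gives $\mu_1^t+\mu_2^s+\mu_3+\mu_4=0$. Thus $\mu_1^t=-\mu_2^s$ for all $s$ and $t$, which proves the first sentence.

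Translate $x$ in $\C^2/\Pi$ along a generic path from $0$ to $\lambda$. The cylinder it sweeps out misses $\Lambda/\Pi$, and it projects to a torus in $\C^2/\Lambda$ representing $e_u\wedge\lambda$. Its intersection number with $\Ll_i/\Pi$ is therefore $\omega_i(e_u,\lambda)$. Removing small disks around the intersection points gives
\[
\pm([x+\lambda]-[x])=\sum_i\omega_i(e_u,\lambda)\mu_i
=(\omega_1-\omega_2)(e_u,\lambda)\,\mu_1+(\omega_3-\omega_4)(e_u,\lambda)\,\mu_3 .
\]
By \eqref{e:forms} the right side is $-j\mu_1-k\mu_3$. The same calculation for $y$, with $e_v$ in place of $e_u$, gives $-k\mu_1+j\mu_3$.
\end{proof}

\section{Branched covers}\label{s:covers}

Fix $n\geq1$ and an admissible $f$. Choose an integer $r$ with
\[
r^2\equiv-1\pmod f,\qquad \gcd(r,nf)=1 .
\]
Any square root of $-1$ modulo $f$ is prime to $f$, and the Chinese remainder theorem lets us make it prime to $n$ as well. Put
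\[
\varphi=s+rt,\qquad \Lambda'=\{\lambda\in\Lambda:\ \varphi(\lambda)\equiv0 \bmod nf\},\qquad A=\C^2/\Lambda' .
\]
The lattice $\Lambda'$ has index $nf$ in $\Lambda$, and it has the basis
\begin{equation}\label{e:basis}
e_u,\quad e_v,\quad -re_s+e_t,\quad nf\,e_s .
\end{equation}

By \eqref{e:lattices}, each $\Lambda_i$ contains a vector on which $\varphi$ equals $1$ or $r$. So $\Lambda_i+\Lambda'=\Lambda$, and $\Ll_i/\Lambda'$ is a \emph{connected} elliptic curve in the abelian surface $A$. It passes through all $nf$ points of $\Lambda/\Lambda'$. Let $B$ be the blow-up of $A$ at these points, $E$ the sum of the exceptional curves, and $D_i$ the proper transform of $\Ll_i/\Lambda'$. The curves $D_1,\dots,D_4$ are disjoint, and
\begin{equation}\label{e:B}
e(B)=nf,\qquad K_B=E,\qquad E^2=D_i^2=-nf,\qquad E\cdot D_i=nf .
\end{equation}

Let $M=B\setminus\bigcup D_i$ and $G=\pi_1(M)$. Then $V\to M$ is a regular covering with group $\Lambda'/\Pi$, so there is an exact sequence
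\begin{equation}\label{e:exact}
1\longrightarrow\Gamma\longrightarrow G\longrightarrow\Lambda'/\Pi\longrightarrow1 .
\end{equation}
We keep the names $x$ and $y$ for the images of these loops in $M$.

\begin{lemma}\label{l:character}
There is a homomorphism $c\colon G\to\Z/f$ which sends the meridians of $D_1,D_2,D_3,D_4$ to $1,-1,r,-r$ respectively, and satisfies $c(x)=c(y)=0$.
\end{lemma}

\begin{proof}
Consider the Gysin sequence
\[
H^1(M;\Z/f)\longrightarrow\bigoplus_{i=1}^4H^0(D_i;\Z/f)\longrightarrow H^2(B;\Z/f).
\]
The first map evaluates a class on the four meridians. The second sends $(a_i)$ to the Poincar\'e dual of $\sum a_iD_i$. For $(a_i)=(1,-1,r,-r)$ the exceptional classes cancel, and this dual is the pullback from $A$ of the class of
\[
(\omega_1-\omega_2)+r(\omega_3-\omega_4)=(-du+r\,dv+r\,dt)\wedge d\varphi-(1+r^2)\,dv\wedge dt .
\]
The identity follows from \eqref{e:forms}. The values of $\varphi$ on $\Lambda'$ are divisible by $f$, and so is $1+r^2$. Hence the class vanishes in $H^2(A;\Z/f)$, and there is a homomorphism with the required values on the meridians.

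We may add to it any homomorphism which factors through $G\to\pi_1(B)=\Lambda'$, without changing those values. The loops $x$ and $y$ map to $e_u$ and $e_v$, which belong to the basis \eqref{e:basis}. So we can arrange $c(x)=c(y)=0$.
\end{proof}

Let $H=\ker c$. The $f$-fold cyclic cover of $M$ with fundamental group $H$ extends to a branched cover $\pi\colon Y\to B$, where $Y=Y(n,f)$ is a projective surface. It is smooth because the branch locus is smooth. Since $\pm1$ and $\pm r$ generate $\Z/f$, the cover is totally ramified over each $D_i$. Thus $T_i=\pi^{-1}(D_i)$ is an elliptic curve which maps isomorphically to $D_i$, and $\pi^*D_i=fT_i$.

\begin{proposition}\label{p:Y}
The surface $Y$ contains no rational curve, and
\[
T_i^2=-n,\qquad e(Y)=nf^2,\qquad c_1^2(Y)=3nf^2-4n .
\]
\end{proposition}

\begin{proof}
By \eqref{e:B} we have $f^2T_i^2=fD_i^2=-nf^2$. The branch curves are tori, so $e(Y)=f\,e(B)$. With $\theta=1-1/f$, the Hurwitz formula gives $K_Y=\pi^*(E+\theta\sum D_i)$ in rational cohomology. Therefore
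\[
K_Y^2=f\cdot nf\,(-1+8\theta-4\theta^2)=nf^2\bigl(3-4(1-\theta)^2\bigr)=3nf^2-4n .
\]
A rational curve in $Y$ would map to a point of $A$, so it would lie over an exceptional curve. The preimage of an exceptional curve is an $f$-fold cover of a sphere, totally ramified at four points. It is a smooth connected curve of genus $f-1\geq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:complex}]
The surface $Y(n,f)$ has no rational curves and has $c_1^2>0$, so it is minimal and of general type. Noether's formula gives $\chi_h=(c_1^2+e)/12=n(f^2-1)/3$. Hence $9\chi_h-c_1^2=n$.
\end{proof}

\begin{remark}
The open surface $Y\setminus\bigcup T_i$ is an unbranched cover of degree $nf^2$ of Hirzebruch's ball quotient, and the $T_i$ compactify its four cusps. The proofs make no use of the complex hyperbolic metric.
\end{remark}

\section{Constructions of symplectic exotic $4$-manifolds}\label{s:exotic}

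\subsection{The construction}
From now on $n=9$. Give $Y=Y(9,f)$ a K\"ahler form. It contains four disjoint symplectic tori $T_1,\dots,T_4$ of square $-9$. By Proposition \ref{p:Y},
\begin{equation}\label{e:Y}
e(Y)=9f^2,\qquad\sigma(Y)=3f^2-12 .
\end{equation}

Recall that $x$ is a push-off of an essential simple closed curve in $D_1$. Since $c(x)=0$, it lifts to a closed loop $\tilde x$ in $\partial\nu T_1$, which projects to a primitive class in $H_1(T_1;\Z)$. In the same way $y$ lifts to a loop $\tilde y$ in $\partial\nu T_2$.

Let $X_f$ be the result of cubic surgery on $Y$ along $T_1$, $T_2$ and $T_3$. By Lemma \ref{l:gluing}, we choose the first two gluings so that $\tilde x$ and $\tilde y$ are null-homotopic in the corresponding copies of $W$. The third gluing is arbitrary. Let $X_f'$ be the result of a further cubic surgery along $T_4$, with any gluing. Both manifolds are symplectic.

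\subsection{The homeomorphism type}
Let $N$ be the normal closure of $x$ and $y$ in $G$. It is contained in both $\Gamma$ and $H$.

\begin{proposition}\label{p:collapse}
The homomorphism $H/N\to\Lambda'/\Pi$ induced by \eqref{e:exact} is an isomorphism.
\end{proposition}

\begin{proof}
By Proposition \ref{p:abelian}, the group $\Gamma/N$ is a quotient of $H_1(V;\Z)$, and it is generated by $\mu_1$ and $\mu_3$. For $\lambda\in\Lambda'$, the loops $x+\lambda$ and $y+\lambda$ in $V$ are lifts of the loops $x$ and $y$ in $M$. They represent $G$-conjugates of $x$ and $y$, so they vanish in $\Gamma/N$. Apply Lemma \ref{l:homology} to $\lambda=-re_s+e_t$ and to $\lambda=9f e_s$. We obtain the following relations in $\Gamma/N$:
\[
\mu_3=r\mu_1,\qquad \mu_1+r\mu_3=0,\qquad 9f\mu_1=0 .
\]
So $\Gamma/N$ is generated by $\mu_1$, and its order divides $\gcd(1+r^2,9f)$. This greatest common divisor is $f$, because $1+r^2$ is divisible by $f$ and is not divisible by $3$.

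Since $c(\mu_1)=1$, it follows that $c\colon\Gamma/N\to\Z/f$ is an isomorphism. Its injectivity says that $H\cap\Gamma=N$, and its surjectivity says that $H\Gamma=G$. The proposition now follows from \eqref{e:exact}.
\end{proof}

\begin{lemma}\label{l:simply}
The manifolds $X_f\setminus\nu T_4$, $X_f$ and $X_f'$ are simply connected.
\end{lemma}

\begin{proof}
The fundamental group of $Y\setminus\bigcup\nu T_i$ is $H$. The map $\pi_1(\partial W)\to\pi_1(W)$ is onto by Lemma \ref{l:gluing}, so van Kampen's theorem gives a surjection
\[
q\colon H\longrightarrow\pi_1(X_f\setminus\nu T_4).
\]
Every $G$-conjugate of $x$ is represented, up to conjugacy in $H$, by one of the $f$ lifts of $x$. These lifts differ by rotations of the circle fibers of $\partial\nu T_1$, so they are all freely homotopic to $\tilde x$. The same holds for $y$. By our choice of gluings, $q$ factors through $H/N\cong\Lambda'/\Pi$.

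The circle fiber of $\partial\nu T_3$ maps to zero in $\Lambda'$, so $q$ kills it. This fiber generates the fundamental group of the third copy of $W$, and therefore $q$ kills all of $\pi_1(\partial\nu T_3)$. The image of $\pi_1(\partial\nu T_3)$ in $\Lambda'$ is $\pi_1(D_3)=\Lambda_3\cap\Lambda'$. By \eqref{e:lattices} we have $\Lambda=\Pi\oplus\Lambda_3$. As $\Pi\subset\Lambda'$, the group $\Lambda_3\cap\Lambda'$ maps onto $\Lambda'/\Pi$. Hence $q$ is trivial, and $X_f\setminus\nu T_4$ is simply connected.

We obtain $X_f$ and $X'_f$ by attaching $\nu T_4$ and $W$ respectively. The fundamental group of each of these pieces is generated by that of its boundary.
\end{proof}

\begin{lemma}\label{l:homeo}
The manifolds $X_f$ and $X_f'$ have the characteristic numbers and homeomorphism types stated in Theorem \ref{theo:main}.
\end{lemma}

\begin{proof}
By \eqref{e:Y} and Lemma \ref{l:numbers},
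\[
e(X_f)=9f^2+9,\quad\sigma(X_f)=3f^2-9,\qquad e(X_f')=9f^2+12,\quad\sigma(X_f')=3f^2-8 .
\]
These give the stated values of $\chi_h$, $c_1^2$ and $b_2^\pm$. An admissible $f$ is not divisible by $4$, so $3f^2$ is congruent to $3$ or $4$ modulo $8$. Neither signature is divisible by $8$, and so both intersection forms are odd. They are indefinite, hence diagonalizable, and Freedman's theorem \cite{Fre} identifies the homeomorphism types.
\end{proof}

\subsection{Minimality}
We need the following case of a theorem of Usher.

\begin{theorem}[Theorem 1.1 of \cite{Ush}]\label{theo:usher}
Let $Z$ be a symplectic sum of closed symplectic $4$-manifolds $Z_1$ and $Z_2$ along surfaces of positive genus. If $Z_1$ and $Z_2$ are minimal and neither is an $S^2$-bundle over a surface, then $Z$ is minimal.
\end{theorem}

\begin{proposition}\label{p:minimal}
The manifolds $X_f$ and $X'_f$ are minimal.
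\end{proposition}

\begin{proof}
The class of a symplectic sphere of square $-1$ is represented by a union of $J$-holomorphic spheres for every tame almost complex structure $J$ \cite{McD}. Since $Y$ contains no rational curve, it is minimal as a symplectic manifold. The projective plane is also minimal. An $S^2$-bundle has Euler characteristic at most $4$ and divisible by $4$. This excludes $\CP$, as well as $Y$ and every manifold obtained from $Y$ by cubic surgeries. Apply Theorem \ref{theo:usher} to each surgery in turn.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
By Lemmas \ref{l:simply} and \ref{l:homeo} and Proposition \ref{p:minimal}, it remains only to distinguish the smooth structures. Both manifolds are symplectic with $b_2^+>1$, so their Seiberg--Witten invariants are nonzero \cite{Tau1}. The standard manifolds in the statement are connected sums of two pieces with $b_2^+>0$, and so their invariants vanish.
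\end{proof}

\section{Infinitely many exotic smooth structures}\label{s:infinite}

\begin{lemma}\label{l:torus}
For a suitable symplectic form, $X_f'$ contains a symplectic torus $R$ of square zero with simply connected complement.
\end{lemma}

\begin{proof}
Choose simple closed curves $\alpha,\beta\subset T_4$ meeting transversely once. A standard symplectic neighborhood of $T_4$ in $X_f$ has a Hamiltonian circle action rotating the normal disks. The orbits of a fixed radius over $\alpha$ form a Lagrangian torus $R$, which has square zero. If we perform the last surgery in a smaller neighborhood, then $R$ remains Lagrangian, and we can write
\[
X_f'=(X_f\setminus\nu T_4)\cup(\partial\nu T_4\times[0,1])\cup W,\qquad R\subset\partial\nu T_4\times\{1/2\}.
\]
The circle fiber generates $\pi_1(W)$, so there is a section $\tilde\beta$ of $\partial\nu T_4$ over $\beta$ which is null-homotopic in $W$. It is null-homotopic in $X_f\setminus\nu T_4$ by Lemma \ref{l:simply}. The two null-homotopies and the annulus $\tilde\beta\times[0,1]$ form a map of a sphere which meets $R$ transversely in a single point. Hence $[R]\neq0$ in real homology, and the meridian of $R$ is null-homotopic in the complement. It follows that $\pi_1(X_f'\setminus R)=\pi_1(X_f')=1$. Finally, a homologically essential Lagrangian torus becomes symplectic after a small perturbation of the form \cite[Lemma 1.6]{Gom}.
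\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:infinite}]
For a knot $K\subset S^3$, let $Z_K$ be the result of knot surgery on $X_f'$ along $R$. Since $X'_f$ and the complement of $R$ are simply connected, $Z_K$ is homeomorphic to $X'_f$. The Fintushel--Stern formula (\cite{FS2}, \cite[Lecture 3]{FS3}) states that in the group ring $\Z[H_2(X'_f;\Z)]$,
\begin{equation}\label{e:knot}
SW(Z_K)=SW(X_f')\cdot\Delta_K(\xi^2),
\end{equation}
where $\xi$ corresponds to $[R]$ and $\Delta_K$ is the symmetrized Alexander polynomial. We have seen that $SW(X_f')\neq0$.

Let $K$ be the $(2,2g+1)$ torus knot, $g\geq1$, and let $M_K$ be its $0$-surgery. As $K$ is fibered, $Z_K$ is a symplectic sum of $X'_f$ and the aspherical manifold $S^1\times M_K$ along tori. The perturbation in Lemma \ref{l:torus} preserves minimality, so $Z_K$ is minimal by Theorem \ref{theo:usher}. Choose a coset of $\Z[R]$ which meets the support of $SW(X'_f)$, and consider the two extreme terms of \eqref{e:knot} in that coset. They are basic classes of $Z_K$ which differ by $k[R]$ for some $k\geq4g$. The largest divisibility of a difference of two distinct basic classes is a finite diffeomorphism invariant, and it tends to infinity with $g$. So these manifolds have infinitely many diffeomorphism types.

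Now let $K$ be a twist knot whose Alexander polynomial has leading coefficient $j\geq2$. By \eqref{e:knot}, the coefficient of $SW(Z_K)$ at each vertex of the convex hull of its support is a nonzero multiple of $j$. These manifolds therefore also have infinitely many diffeomorphism types. On a symplectic manifold with $b_2^+>1$, the canonical class is the unique basic class whose pairing with the symplectic class is largest, and its coefficient is $\pm1$ \cite{Tau1,Tau2}. It would be a vertex with coefficient not divisible by $j$, so $Z_K$ has no symplectic structure compatible with its orientation.

It remains to consider the opposite orientation. The copy of $W$ attached along $T_1$ is disjoint from $R$, and we use it to show that $SW(\overline{Z_K})=0$. The almost toric fibration of $\CP$ with three nodal fibers has a cubic as its boundary divisor \cite{Sym}. It exhibits $W$ as a torus fibration over a disk with three fishtail fibers, whose regular fiber is the circle bundle over an essential simple closed curve in $T_1$. This fiber is nonzero in $H_2(Z_K;\R)$. Indeed, the two copies of $W$ attached along $T_2$ and $T_3$ make $H_1(X_f'\setminus(W\cup\nu R);\R)$ vanish on the classes coming from $\partial\nu T_1$. The reason is that $H_1(Y\setminus\bigcup\nu T_i;\R)$ is spanned by the classes of $\tilde x$, $\tilde y$ and $H_1(\partial\nu T_3;\R)$, by Proposition \ref{p:collapse} and the proof of Lemma \ref{l:simply}. It therefore has dimension at most four and maps isomorphically onto $\Lambda\otimes\R=(\Lambda_2\oplus\Lambda_3)\otimes\R$. So a multiple of a loop in $\partial\nu T_1$ which crosses the fiber once bounds a surface on both sides, and the resulting closed surface has nonzero intersection number with the fiber. A fishtail fiber thus gives an essential immersed sphere of square zero in $\overline{Z_K}$ with no positive double points. Since $b_2^+(\overline{Z_K})>1$, the Seiberg--Witten invariants of $\overline{Z_K}$ vanish \cite{FS4}, and $\overline{Z_K}$ is not symplectic \cite{Tau1}.
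\end{proof}

\end{document}
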